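\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\C}{\mathcal C}
\newcommand{\II}{\mathrm{II}}

\title[Minimal spheres and the Penrose inequality]{Minimal spheres and the Penrose inequality with positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Physicists proposed that, when the cosmological constant is positive, the areas of a black hole horizon and of the cosmological horizon obey a joint bound that is attained by the Schwarzschild--de Sitter metrics. The counterexamples of Brendle--Marques--Neves show that such bounds fail if an arbitrary minimal surface plays the role of the cosmological horizon. We prove the bound for the minimal surface of least area. Let \(\Omega\) be a compact connected orientable three-manifold with scalar curvature \(R\ge\Lambda_0>0\) and strictly stable minimal boundary. If \(A_b\) is the area of a boundary sphere and \(A_c\) is the least area of a closed minimal surface in the interior, then \(A_b+\sqrt{A_bA_c}+A_c\le 24\pi/\Lambda_0\). Equality forces \(\Omega\) to contain a Schwarzschild--de Sitter region. No assumption is made on the Ricci curvature or on the number of horizons. The proof shows that inverse mean curvature flow can be run in a compact manifold until its area reaches the min-max width.
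\end{abstract}

\maketitle

\section{Introduction}

In 1984, Boucher--Gibbons--Horowitz \cite{BGH} proposed that a positive cosmological constant limits the area of horizons. Time-symmetric initial data with cosmological constant \(\Lambda_0/2\) and nonnegative energy density are three-manifolds with \(R\ge\Lambda_0\), and horizons in them are minimal surfaces. The model is the Schwarzschild--de Sitter metric
\begin{equation}\label{eq:sds}
\frac{dr^2}{V(r)}+r^2g_{S^2},\qquad V(r)=1-\frac{\Lambda_0}{6}r^2-\frac{2m}{r},\qquad r_b\le r\le r_c,
\end{equation}
where \(r_b<r_c\) are the positive zeros of \(V\). The black hole horizon \(\{r=r_b\}\) is a strictly stable minimal sphere, and the cosmological horizon \(\{r=r_c\}\) is a minimal sphere of index one. Their areas satisfy \(A_b+\sqrt{A_bA_c}+A_c=24\pi/\Lambda_0\) for every admissible mass \(m\). The analogue of the Penrose inequality is therefore the following.

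\begin{question}[{cf.\ \cite{BGH,MKNI}}]\label{q:penrose}
In a three-manifold with \(R\ge\Lambda_0\), do the areas of a black hole horizon and of the cosmological horizon satisfy \(A_b+\sqrt{A_bA_c}+A_c\le24\pi/\Lambda_0\)?
\end{question}

For vanishing cosmological constant, the Riemannian Penrose inequality is a theorem of Huisken--Ilmanen \cite{HI} and Bray \cite{B2}. In the positive case, the arguments in the physics literature presuppose a suitable foliation between the horizons. Some hypothesis on the cosmological horizon is necessary: Brendle--Marques--Neves \cite{BMN} constructed hemispheres with \(R\ge\Lambda_0\) and totally geodesic boundary of area greater than \(24\pi/\Lambda_0\). Area bounds for static metrics are due to Ambrozio \cite{A} and Borghini--Mazzieri \cite{BM}, and a local rigidity theorem for \eqref{eq:sds} is due to M\'aximo--Nunes \cite{MaN}. Agostiniani--Borghini--Mazzieri \cite{ABM} obtained a Penrose-type inequality for a different invariant, which they call the \(1\)-harmonic mass.

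Each of the two areas has been bounded separately. A stable minimal sphere has area at most \(8\pi/\Lambda_0\); see Bray--Brendle--Neves \cite{BBN} for the equality case. Marques--Neves \cite{MN1} bounded the width of a three-sphere of positive Ricci curvature by \(24\pi/\Lambda_0\), and Talipov \cite{T} bounded its four Simon--Smith widths by \(12\pi(i+1)/\Lambda_0\), \(i=1,\ldots,4\). Positive Ricci curvature excludes stable spheres. Once these are allowed, the width is unbounded by the examples of Montezuma \cite{Mo}, although a minimal surface of area at most \(24\pi/\Lambda_0\) still exists. This was shown by Song \cite{So1} for closed manifolds and by Marques--Neves \cite[Proposition 5.1]{MN3} for bumpy manifolds with stable boundary.

We answer Question \ref{q:penrose} by taking the cosmological horizon to be the minimal surface of least area. For a compact three-manifold \(\Omega\), let \(A_c(\Omega)\) be the infimum of the areas of closed connected embedded minimal surfaces in its interior, with one-sided surfaces counted twice.

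\begin{theorem}\label{thm:main}
Let \((\Omega,g)\) be a compact connected orientable three-manifold with \(R_g\ge\Lambda_0>0\), whose boundary is a nonempty union of strictly stable minimal surfaces. Let \(S\) be a boundary component and \(A_b\) its area. Then \(A_c=A_c(\Omega)\) is finite and
\begin{equation}\label{eq:main}
A_b+\sqrt{A_bA_c}+A_c\le\frac{24\pi}{\Lambda_0}.
\end{equation}
If equality holds, then \(\Omega\) contains an isometric copy of the region \(\{r_b\le r<r_c\}\) of \eqref{eq:sds}, with \(S=\{r=r_b\}\) and \(4\pi r_c^2=A_c\). Equality occurs for every value \(A_b\in(0,8\pi/\Lambda_0)\).
\end{theorem}

The two bounds recalled above are the limiting cases \(A_b=A_c\) and \(A_b=0\) of \eqref{eq:main}. As in \cite{HI}, the number \(A_b\) is the area of a single horizon. Here this is unavoidable, since the double of \eqref{eq:sds} across \(\{r=r_c\}\) attains equality and has two boundary components.

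The proof is based on the monotonicity of the Hawking mass under the weak inverse mean curvature flow of Huisken--Ilmanen. The closest earlier use of this flow is by Xu \cite{X}, who ran it in covers of manifolds of positive scalar curvature. In a compact manifold the flow is not available as it stands, because it jumps at once to the whole space. We observe that below the min-max width every surface has a well-defined small side, much as in the tangles of Robertson--Seymour \cite{RS}. If only jumps to small sets are allowed, the flow can be continued until its area reaches the width. The other horizons need separate treatment, since the jumps by which \cite{HI} pass them increase the area, and this can lower the Hawking mass when \(\Lambda_0>0\). We replace them by cylinders which the flow is allowed to enter.

\subsection*{Applications.}
Marques--Neves \cite[Proposition 3.4]{MN3} showed that, for a bumpy metric, every two-sided stable minimal surface is disjoint from a larger one of index one. With a lower bound on the scalar curvature we obtain a sharp estimate for this pair.

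\begin{corollary}\label{cor:closed}
Let \((M,g)\) be a closed orientable three-manifold with a bumpy metric and \(R_g\ge\Lambda_0>0\). For every embedded stable minimal two-sphere \(S\) there is a closed connected embedded minimal surface \(\Sigma\) of index one, disjoint from \(S\), whose area satisfies
\[
|S|<|\Sigma|,\qquad |S|+\sqrt{|S|\,|\Sigma|}+|\Sigma|\le\frac{24\pi}{\Lambda_0}.
\]
\end{corollary}

A region with many horizons must have a small one.

\begin{corollary}\label{cor:many}
Let \(\Omega\) be as in Theorem \ref{thm:main}, with \(k\) boundary components and no closed embedded two-sided stable minimal surface in its interior. Put \(n=\lceil k/2\rceil\). Then some boundary component has area at most
\[
\frac{24\pi}{(1+\sqrt n+n)\Lambda_0}.
\]
\end{corollary}

For \(k=3\) this is \(24\pi/((3+\sqrt2)\Lambda_0)\), the constant in Xu's gap theorem for the \(\pi_2\)-systole \cite{X}.

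\section{Main result}

We rescale so that \(\Lambda_0=6\). Surfaces are closed and embedded, and \(|\Sigma|\) denotes area. On a two-sided surface with second fundamental form \(\II\), mean curvature \(H\) and Gauss curvature \(K\), the Gauss equation reads
\begin{equation}\label{eq:gauss}
q:=\operatorname{Ric}(\nu,\nu)+|\II|^2=\tfrac12\left(R+|\II|^2+H^2\right)-K.
\end{equation}
Hence a connected orientable two-sided stable minimal surface is a sphere of area at most \(4\pi/3\). The inequality is strict if the surface is strictly stable.

Call \(\Omega\) an \emph{exterior region} if it is as in Theorem \ref{thm:main} and its interior contains no two-sided stable minimal surface. Fix such a region, with boundary spheres \(S=S_1,S_2,\ldots,S_k\). Attach a ball \(D_j\) to each \(S_j\), and extend \(g\) smoothly to the resulting closed manifold \(M\). Every connected two-sided surface separates \(M\). Otherwise, minimizing area in \(\Omega\) in a suitable integral homology class would give a nonseparating two-sided stable minimal surface, which would lie in the interior.

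Let \(\C\) be the space of sets of finite perimeter in \(M\) that contain or are disjoint from each \(D_j\), with distance \(\vol(E\triangle F)\). On \(\C\) the perimeter \(P\) depends only on \(g|_\Omega\). We use throughout that the sets \(\{P\le c\}\) are compact and that
\begin{equation}\label{eq:sub}
P(E\cap F)+P(E\cup F)\le P(E)+P(F).
\end{equation}
Write \(I(E)=\{j:D_j\subset E\}\) and \(D_I=\bigcup_{j\in I}D_j\). The index set \(I(E)\) is constant along paths in \(\C\). Define
\[
W_I=\inf_{\{E_t\}}\sup_tP(E_t),\qquad W=\min_IW_I,
\]
where \(\{E_t\}\) ranges over the paths in \(\C\) from \(D_I\) to \(D_I\cup\Omega\). This is the mod two version of the width \(W^{(1)}\) of \cite{MN3}. Each \(S_j\) lies in the boundary of one of the two endpoints, so \(W\ge|S_j|\).

We need the following form of the Almgren--Pitts theorem \cite{P}. \emph{If the metric on a compact three-manifold with strictly stable minimal boundary is bumpy, then \(W_I\) exceeds the perimeter of both endpoints, and the interior contains a connected two-sided minimal surface of index one and area at most \(W_I\).} This follows from Zhou's multiplicity one theorem \cite[Theorem 4.1]{Z2} and the index estimates of Marques--Neves \cite{MN2}. See \cite[Proposition 3.1]{MN3}, whose proof is written for one choice of \(I\) and is the same for the others. The interpolation theorems in \cite[Section 5]{Z1} allow paths that are continuous only in the flat topology.

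We will see that \(A_c\le W\). The substance of Theorem \ref{thm:main} is thus an estimate for the width.

\begin{theorem}\label{thm:width}
Let \(\Omega\) be an exterior region with \(R\ge6\), and let \(a=|S|\). Then
\[
a+\sqrt{aW}+W\le4\pi .
\]
If equality holds, then \(\Omega\) contains the region \(\{r_b\le r<r_c\}\) of \eqref{eq:sds}, with \(S=\{r=r_b\}\) and \(4\pi r_c^2=W\).
\end{theorem}

\begin{remark}
The minimum over \(I\) is what separates \(W\) from the width of a closed manifold, which is unbounded under \(R\ge6\) by \cite{Mo}. In \(W\), each horizon may be assigned to either end of the sweepout.
\end{remark}

The first lemma is a variant of the interpolation lemma of Almgren and Pitts.

\begin{lemma}\label{lem:path}
There is a constant \(C\) with the following property. If \(E,F\in\C\) and \(v=\vol(E\triangle F)\) is sufficiently small, then \(E\) and \(F\) are joined by a path in \(\C\) along which
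\[
P\le\max\{P(E),P(F)\}+Cv^{2/3}.
\]
\end{lemma}

\begin{proof}
For small \(v\) we have \(I(E)=I(F)\). Put \(r=v^{1/3}\) and take a maximal \(r\)-separated set \(\{x_i\}\) in \(M\). By the coarea formula, there are radii \(r_i\in(r,2r)\) such that the balls \(B_i=B(x_i,r_i)\) satisfy
\[
\sum_i\mathcal H^2\bigl((E\triangle F)\cap\partial B_i\bigr)\le Cv/r
\]
and their boundaries are null sets for the perimeter measures of \(E\) and \(F\). The cells \(Q_i=B_i\setminus\bigcup_{j<i}B_j\) partition \(M\). List them so that those with \(P(F;Q_i)\le P(E;Q_i)\) come first, and let \(X_l\) agree with \(F\) on the first \(l\) cells and with \(E\) elsewhere. The partial sums of \(P(F;Q_i)-P(E;Q_i)\) first decrease and then increase, so
\[
P(X_l)\le\max\{P(E),P(F)\}+Cv/r .
\]
The sets \(X_{l-1}\) and \(X_l\) agree outside some \(B_i\cap\Omega\). Removing \(B(x_i,\rho)\cap\Omega\), for \(0\le\rho\le r_i\), joins both of them to the same set and raises the perimeter by at most \(Cr^2\).
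\end{proof}

Let \(E\in\C\) with \(P(E)<W\). We call \(E\) \emph{small} if it is joined to \(D_{I(E)}\) by a path with \(\sup P<W\), and \emph{large} if it is joined in this way to \(D_{I(E)}\cup\Omega\).

\begin{lemma}\label{lem:small}
The following statements hold in \(\C\).
\begin{enumerate}
\item Every set with \(P<W\) is of exactly one of the two types, and its complement is of the other type. For each \(w<W\) there is \(v>0\) such that two sets with \(P\le w\) at distance at most \(v\) have the same type.
\item If \(E\) is small, then \(P(E)\ge P(D_{I(E)})\), with equality only for \(E=D_{I(E)}\).
\item If \(F\) is small, \(E\subset F\) and \(P(E)<W\), then \(E\) is small.
\item If \(E\) and \(F\) are small and \(P(E)+P(F)<W\), then \(E\cup F\) is small.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that a local minimizer \(E\) of \(P\) in \(\C\) is \emph{trivial}, that is, equal to \(D_I\) or \(D_I\cup\Omega\). Since \(S_j\) is minimal, \(D_j\) minimizes perimeter in sufficiently small balls. Let \(X\) be any set that differs from \(E\) only in such a ball. By \eqref{eq:sub}, passing to \(X\cup D_j\) when \(j\in I(E)\), or to \(X\setminus D_j\) when \(j\notin I(E)\), does not increase the perimeter. So \(E\) minimizes perimeter in small balls without any constraint, and \(\partial E\) is a smooth minimal surface. By the maximum principle, each component is some \(S_j\) or lies in the interior of \(\Omega\). In the second case it would be stable and two-sided, which is excluded.

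Now let \(E\in\C\) and \(\eta>0\). Consider the sets joined to \(E\) by a path with \(\sup P<P(E)+\eta\). By compactness and Lemma \ref{lem:path}, the infimum of \(P\) over these sets is attained, and the minimizer is a local minimizer in \(\C\). Therefore
\begin{equation}\label{eq:descent}
\begin{gathered}
\text{\(E\) is joined, with \(\sup P<P(E)+\eta\),}\\
\text{to a trivial set of perimeter at most \(P(E)\).}
\end{gathered}
\end{equation}
Together with the definition of \(W\) and Lemma \ref{lem:path}, this gives (1) and the inequality in (2). If equality holds in (2), then \(E\) is a local minimizer, hence trivial. For (4), take the paths \(E_t\) and \(F_t\) given by \eqref{eq:descent} with \(\eta\) small, and use \(E_t\cup F_t\).

For (3), suppose that \(E\) is large. Minimize \(P(E')+P(F')\) over the pairs \(E'\subset F'\) with \(E'\) large, \(F'\) small, \(P(E')\le P(E)\) and \(P(F')\le P(F)\). A minimizing pair exists by (1). If a set \(X\) near \(E'\) had \(P(X)<P(E')\), then \eqref{eq:sub} would give
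\[
P(X\cap F')<P(E')\qquad\text{or}\qquad P(X\cup F')<P(F').
\]
The set \(X\cap F'\) is near \(E'\) and the set \(X\cup F'\) is near \(F'\), so by (1) we could improve the pair. Thus \(E'\) is a local minimizer, and by symmetry so is \(F'\). Both are trivial. Then \(E'\) contains \(\Omega\) while \(F'\) is disjoint from it, a contradiction.
\end{proof}

\begin{lemma}\label{lem:least}
We have \(A_c\le W\). Moreover, every connected two-sided minimal surface in the interior of \(\Omega\) has area at least \(W\).
\end{lemma}

\begin{proof}
Approximate \(g\) by bumpy metrics \cite{W} for which \(\partial\Omega\) is minimal. The min-max theorem gives connected two-sided minimal surfaces \(\Sigma_i\) of index one and area at most \(W+o(1)\). By Sharp's theorem \cite{Sh}, a subsequence converges to a connected minimal surface \(\Sigma\) with some multiplicity, which is at least two if \(\Sigma\) is one-sided. The limit is not a boundary component. Indeed, multiplicity one would make \(\Sigma_i\) stable, and higher multiplicity would produce a Jacobi field on \(\Sigma\). By the maximum principle \(\Sigma\) lies in the interior, so \(A_c\le W\).

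Suppose that a connected two-sided minimal surface in the interior has area less than \(W\), and let \(E\) be its small side. Minimize \(P\) among the small sets containing \(E\). As \(\partial E\) is minimal, the first paragraph of the proof of Lemma \ref{lem:small} shows that the minimizer has smooth minimal boundary. The minimizer is small and contains \(E\), so this boundary has a component in the interior of \(\Omega\). That component is stable under outward variations. Since the first Jacobi eigenfunction is positive, it is stable, a contradiction.
\end{proof}

We now choose the fillings of \(S_2,\ldots,S_k\) more carefully. Warping by the first Jacobi eigenfunction is classical; see \cite{MS} for collars of this kind and \cite{So2} for cylindrical ends in min-max theory.

\begin{lemma}\label{lem:cyl}
For \(j\ge2\) one can write \(D_j=C_j\cup Y_j\), with \(C_j=S_j\times[0,L]\) and \(Y_j\) a ball, so that the following holds. The metric \(g|_\Omega\) has a \(C^{1,1}\) extension \(\hat g\) to \(M\), and there are smooth metrics \(g_i\), bounded in \(C^{1,1}\), that converge to \(\hat g\) in \(C^1\) and smoothly away from \(S_2,\ldots,S_k\), such that:
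\begin{enumerate}
\item \(R_{g_i}\ge6\) on \(\Omega\cup\bigcup_jC_j\), and \(R_{\hat g}>6\) on \(C_j\setminus S_j\);
\item the projection \(C_j\to S_j\) does not increase \(\hat g\)-area;
\item for each of these metrics \(\partial Y_j\) is totally geodesic, and every connected surface that meets \(\Omega\), has area at most \(W\) and satisfies \(\int H^2\le18\pi\) stays at distance greater than \(1\) from \(Y_j\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\varphi>0\) be the first Jacobi eigenfunction of \(S_j\), with eigenvalue \(\lambda>0\). Near \(S_j\), write a smooth extension of \(g\) as \(N^2ds^2+g_s\), where \(s>0\) outside \(\Omega\) and \(N=\varphi\) at \(s=0\). Then
\[
R=Q-2N^{-1}\partial_sH-H^2-|\II|^2,\qquad Q:=2K_{g_s}-2N^{-1}\Delta_{g_s}N .
\]
At \(s=0\) we have \(H=0\), \(\partial_sH=\lambda\varphi\) and \(Q\ge6+2\lambda\). So on some interval \([0,s_0]\) we have \(H\ge0\), \(Q\ge6+\lambda\) and \(R\ge6-Cs\).

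Let \(\theta\) be a concave nondecreasing function with \(\theta(s)=s\) for \(s\le0\) and \(\theta\le s_0\). By the formula above, the metric \(N(\cdot,\theta(s))^2ds^2+g_{\theta(s)}\) has, for \(s>0\), scalar curvature
\[
\theta'^2R+(1-\theta'^2)Q-2\theta''H/N\ \ge\ 6+\lambda(1-\theta'^2)-C\theta .
\]
Take \(\kappa>\max\{C/\lambda,1/s_0\}\), and choose \(\theta\) of class \(C^{1,1}\) and smooth on \([0,\infty)\), with \(\theta'\le(1-\kappa s)_+\) there. Then \(\theta\le\min\{s,1/\kappa\}\), and the right side exceeds \(6\) for \(s>0\). This defines \(\hat g\). It is independent of \(s\) for \(s\ge1/\kappa\), and we cap it off smoothly a little beyond \(s=L\).

Translating \(\theta'\) to the right by \(1/i\) and mollifying gives smooth metrics with \(R\ge6-o(1)\). Rescaling by factors tending to \(1\) gives \(g_i\). Statement (2) holds because \(H\ge0\), so that the area form of \(g_{\theta(s)}\) is nondecreasing in \(s\).

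Finally, the monotonicity formula \cite{Si} gives, for a surface \(\Gamma\), a point \(x\in\Gamma\) and small \(\rho\),
\begin{equation}\label{eq:simon}
1\le C\Bigl(\rho^{-2}|\Gamma\cap B(x,\rho)|+\int_{\Gamma\cap B(x,\rho)}H^2\Bigr).\end{equation}
A connected surface crossing the product part of \(C_j\) therefore has \(|\Gamma|+\int H^2\ge c(L-C)\). This gives (3) for large \(L\).
\end{proof}

Let \(\C'\) be the space of sets of finite perimeter that contain or are disjoint from each of \(D_1,Y_2,\ldots,Y_k\). For \(E\in\C'\), let \(\pi E\in\C\) be the union of \(E\cap(\Omega\cup D_1)\) with those \(D_j\), \(j\ge2\), for which \(Y_j\subset E\). Suppose that the trace of \(E\cap\Omega\) at \(y\in S_j\) differs from the value of \(E\) on \(Y_j\). Then, for almost every such \(y\), the segment \(\{y\}\times[0,L]\) meets the reduced boundary of \(E\). By Lemma \ref{lem:cyl}(2),
\[
P_g(\pi E)\le P_{\hat g}(E).
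\]
Choose \(w_i\to W\) with \(P_{\hat g}\le(W/w_i)P_{g_i}\), and let \((\gamma,w)\) be either \((\hat g,W)\) or \((g_i,w_i)\). From now on perimeters are measured with \(\gamma\). A set \(E\in\C'\) with \(P(E)<w\) is called small or large according to the type of \(\pi E\). The map \(\pi\) is continuous and commutes with unions and complements. So parts (1), (3) and (4) of Lemma \ref{lem:small} hold in \(\C'\), with \(w\) in place of \(W\).

A \emph{domain} is a small, connected, open set \(G\in\C'\) that contains the interior of \(D_1\) and has boundary of class \(C^1\cap W^{2,2}\). Let \(p(G)\) be the least perimeter of a small set containing \(G\). It is attained, by Lemma \ref{lem:small}(1), and we call the minimizers \emph{envelopes} of \(G\). We say that \(G\) is \emph{tight} if \(p(G)=P(G)\). Put
\[
h(G)=\int_{\partial G}H^2,\qquad \mu(G)=P(G)^{1/2}\bigl(16\pi-4P(G)-h(G)\bigr).
\]
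Up to a constant factor, \(\mu\) is the Hawking mass.

\begin{lemma}\label{lem:envelope}
The boundary of a tight domain is connected and meets \(\Omega\). If \(G\) is a domain with smooth boundary disjoint from the sets \(\overline{Y_j}\), then every envelope \(F\) of \(G\) is a tight domain. Its mean curvature equals that of \(\partial G\) almost everywhere on \(\partial F\cap\partial G\) and vanishes elsewhere. In particular \(h(F)\le h(G)\). If \(\gamma\) is smooth, then \(\partial F\) is \(C^{1,1}\).
\end{lemma}

\begin{proof}
Let \(E\) be a tight domain with boundary components \(\Gamma_1,\ldots,\Gamma_n\). Each of them separates \(M\), so the complement of \(E\) has components \(U_1,\ldots,U_n\) with \(\partial U_l=\Gamma_l\). If all \(U_l\) were small, then \(M\setminus E\) would be small by Lemma \ref{lem:small}(4). Hence some \(U_l\) is large. Then \(M\setminus U_l\) is a small set of perimeter \(|\Gamma_l|\) containing \(E\), and tightness gives \(n=1\). If \(\partial E\) did not meet \(\Omega\), then \(E\) would contain \(\Omega\), and \(\pi E\) would be large.

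By Lemma \ref{lem:small}(1), an envelope \(F\) locally minimizes perimeter subject to the obstacles \(G\) and \(Y_j\). Since \(\partial Y_j\) is minimal, the latter obstacles can be ignored locally, as in Lemma \ref{lem:small}. The regularity of \(\partial F\) and the description of its mean curvature are standard for the obstacle problem; see \cite[Theorem 1.3 and Section 1]{HI}. For \(\gamma=\hat g\), the boundary is \(C^{1,\alpha}\) with bounded weak mean curvature, hence \(W^{2,2}\). By Lemma \ref{lem:small}(3), a component of \(F\) not containing \(G\) could be discarded, so \(F\) is connected. It is tight by its minimizing property.
\end{proof}

We use the following results of Huisken--Ilmanen \cite[Sections 1 and 3--5]{HI}. Let \((U,\tilde g)\) be a complete connected three-manifold with conical ends. Let \(F\Subset U\) be a connected open set with \(C^{1,1}\) boundary that minimizes perimeter among its bounded supersets. The weak inverse mean curvature flow from \(F\) is an increasing family of bounded open sets \(E_t\), with \(E_0=F\) and \(E_t=\bigcup_{s<t}E_s\) for \(t>0\), having these properties.
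\begin{itemize}
\item[(a)] \(E_t\) is connected, minimizes perimeter among its bounded supersets, and has perimeter \(e^tP(F)\).
\item[(b)] \(\partial E_t\) is \(C^{1,\alpha}\), with weak mean curvature bounded locally uniformly in \(t\). As \(t\downarrow T\), it converges in \(C^1\) to the boundary of a set \(E_T^+\supset E_T\) with the same perimeter as \(E_T\).
\item[(c)] For \(0\le t_1<t_2\),
\[
h(E_{t_2})\le h(E_{t_1})+\int_{t_1}^{t_2}\Bigl(4\pi\chi(\partial E_t)-\tfrac12h(E_t)-\int_{\partial E_t}R\Bigr)dt .
\]
\end{itemize}
Existence is \cite[Theorem 3.1]{HI}, extended to \(C^{1,1}\) initial data by the smoothing in \cite[Lemma 5.6]{HI}, and (c) is \cite[Growth Formula 5.7]{HI}.

The next lemma is the main step.

\begin{lemma}\label{lem:mass}
Let \(G\) be a tight domain for \(\hat g\) with \(h(G)\le16\pi\). Then
\[
\mu(G)\le W^{1/2}(16\pi-4W).
\]
\end{lemma}

\begin{proof}
We first work with \((\gamma,w)=(g_i,w_i)\), and show that every tight \(C^{1,1}\) domain \(F\) with \(h(F)\le17\pi\) satisfies
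\begin{equation}\label{eq:smoothmass}
\mu(F)\le w^{1/2}(16\pi-4w).
\end{equation}
Fix \(P(F)<w'<w''<w\), and let \(v\) be given by Lemma \ref{lem:small}(1) at the level \(w''\). Write \(\mathcal N_\rho\) for \(\rho\)-neighborhoods. By \eqref{eq:simon}, a surface with area at most \(w\) and \(\int H^2\le18\pi\) contains the centers of at most \(C\rho^{-2}\) disjoint balls of radius \(\rho\). So there is \(\delta\in(0,1)\) such that the \(\delta\)-neighborhood of every such surface has volume at most \(v\).

\smallskip
\noindent\emph{Claim.} Let \(F\) be a tight \(C^{1,1}\) domain with \(A:=P(F)<w'\) and \(h(F)\le18\pi\), and let \(\eta>0\). Then either \(\mu(F)\le\sqrt{w'}(16\pi-4w')\), or there is a tight \(C^{1,1}\) domain \(F'\supset F\) such that
\[
\begin{gathered}
P(F')<w',\qquad \mu(F')\ge\mu(F)-\eta,\qquad h(F')\le\max\{h(F),16\pi\}+\eta,\\
F'\not\subset\mathcal N_{\delta/4}(F).
\end{gathered}
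\]

Choose a connected open set \(U\) with smooth boundary and \(\mathcal N_{3\delta/4}(F)\subset U\subset\mathcal N_\delta(F)\). By Lemmas \ref{lem:cyl}(3) and \ref{lem:envelope}, every set \(X\) of finite perimeter with \(F\subset X\subset U\) belongs to \(\C'\). By the choice of \(\delta\), it is small whenever \(P(X)\le w''\). In particular \(U\ne M\).

Let \(Z\) be the closure of \(\mathcal N_{\delta/2}(F)\). Give \(U\) a complete metric \(\tilde g\) with conical ends that equals \(\gamma\) on \(Z\), is conformal to \(\gamma\) near \(Z\), and is strictly larger than \(\gamma\) on \(U\setminus Z\). Since \(F\) is tight, it minimizes \(\tilde g\)-perimeter among its bounded supersets in \(U\). Let \(E_t\) be the weak flow from \(F\) in \((U,\tilde g)\). As long as \(Ae^t\le w''\), the sets \(E_t\) and \(E_t^+\) are small.

Let \(T\) be the supremum of the times \(t\in[0,\log(w'/A)]\) such that
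\begin{equation}\label{eq:stop}
E_s\subset\mathcal N_{\delta/4}(F)\quad\text{and}\quad p(E_s)=Ae^s
\end{equation}
for all \(s\le t\). The function \(p\) is monotone under inclusion, so \eqref{eq:stop} also holds at \(s=T\). For \(t\le T\) the set \(E_t\) is a tight domain. Its boundary is therefore connected, and it lies where \(\tilde g=\gamma\) and \(R\ge6\). By (c), in the sense of distributions on \([0,T]\),
\[
\frac{d}{dt}h(E_t)\le8\pi-\tfrac12h(E_t)-6Ae^t .
\]
It follows that
\begin{equation}\label{eq:geroch}
\mu(E_T)\ge\mu(F),\qquad h(E_T)\le\max\{h(F),16\pi\}.
\end{equation}
If \(Ae^T=w'\), the first alternative of the claim holds.

Suppose that \(Ae^T<w'\). We have
\[
Ae^T=p(E_T)\le P_\gamma(E_T^+)\le P_{\tilde g}(E_T^+)=Ae^T,
\]
so \(\partial E_T^+\subset Z\). On \(Z\) the metrics \(\tilde g\) and \(\gamma\) agree to first order. Thus (b) and (c) show that, measured with \(\gamma\),
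\[
P(E_t)\to Ae^T,\qquad\limsup h(E_t)\le h(E_T)\qquad\text{as }t\downarrow T .
\]
Choose \(t>T\), very close to \(T\), at which \eqref{eq:stop} fails. Let \(\Phi\) be a diffeomorphism that is \(C^2\)-close to the identity, is supported near \(\partial E_t\), and pushes \(\partial E_t\) outward. By mollification there is a smooth domain \(G'\), close to \(E_t\) in \(C^1\cap W^{2,2}\), with \(E_t\subset G'\subset\Phi(E_t)\). Applying \(\Phi\) to an envelope of \(E_t\) shows that \(p(G')\) is as close to \(p(E_t)\) as we wish.

Let \(F'\) be an envelope of \(G'\). Since \(Ae^T\le p(E_t)\le Ae^t\), its perimeter is close to \(Ae^T\). By Lemma \ref{lem:envelope}, \(h(F')\le h(G')\). With \eqref{eq:geroch}, this gives the three inequalities in the claim.

It remains to check that \(F'\not\subset\mathcal N_{\delta/4}(F)\). This is clear if \(E_t\not\subset\mathcal N_{\delta/4}(F)\). Otherwise the failure of \eqref{eq:stop} means that \(p(E_t)<Ae^t\), so we may assume \(P(F')<Ae^t\). By (a), \(F'\) is then not contained in \(\mathcal N_{\delta/4}(F)\), where \(\tilde g=\gamma\). The claim is proved.

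\smallskip
Apply the claim repeatedly, starting from \(F\). The domains increase, and each contains a point at distance at least \(\delta/4\) from the preceding one. These points are \(\delta/4\)-separated, so the number of steps is at most a number \(n_0\) that depends only on \(\delta\) and \((M,\gamma)\). If \(n_0\eta<\pi\), the bound \(h\le18\pi\) persists, and the process must end with the first alternative. Hence
\[
\mu(F)-n_0\eta\le\sqrt{w'}(16\pi-4w').
\]
Letting \(\eta\to0\) and then \(w'\to w\) proves \eqref{eq:smoothmass}.

Now let \(G\) be as in the statement, and approximate it from outside in \(C^1\cap W^{2,2}\) by a smooth domain \(G'\). For large \(i\), let \(F_i\) be an envelope of \(G'\) for \(g_i\). It is also a small superset of \(G\) for \(\hat g\). Therefore
\[
P_{\hat g}(G)-o(1)\le P_{g_i}(F_i)\le P_{\hat g}(G')+o(1),\qquad h_{g_i}(F_i)\le h_{\hat g}(G')+o(1).
\]
Apply \eqref{eq:smoothmass} to \(F_i\), let \(i\to\infty\), and then let \(G'\to G\).
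\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
We know that \(a\le W\) and \(a<4\pi/3\). If \(a=W\), the inequality holds strictly, so assume \(a<W\). We use the metric \(\hat g\) and identify \(D_1\) with its interior. By Lemma \ref{lem:small}(2), every small set containing \(D_1\) has perimeter at least \(a\), and \(D_1\) is its own only envelope. In particular it is tight. Since \(h(D_1)=0\), Lemma \ref{lem:mass} gives
\[
0\le\sqrt W(4\pi-W)-\sqrt a\,(4\pi-a)=(\sqrt W-\sqrt a)\bigl(4\pi-a-\sqrt{aW}-W\bigr).
\]
This is the required inequality.

Suppose that equality holds, and put \(\mu_0=\mu(D_1)\). Then \(\mu_0>0\), and Lemma \ref{lem:mass} says that
\begin{equation}\label{eq:max}
\mu(G)\le\mu_0\quad\text{for every tight domain }G .
\end{equation}
The condition \(h(G)\le16\pi\) can be dropped because \(\mu(G)<0\) when it fails.

We use the following observation twice. \emph{Let \(G_0\) be a domain that is its own only envelope. Suppose that the \(C^2\) surfaces \(\partial G_t\), \(0\le t\le t_0\), foliate an outer collar of \(\partial G_0\) and have \(H>0\) for \(t>0\). Then \(G_t\) is tight for small \(t\).} Indeed, as \(t\to0\), envelopes \(X_t\) of \(G_t\) converge in volume to \(G_0\). Away from \(G_t\) they minimize perimeter in balls of a uniform radius, so the density estimates give \(X_t\subset G_{t_0/2}\) for small \(t\). If \(X_t\ne G_t\), then the minimal part of \(\partial X_t\) touches a leaf with \(H>0\) from inside. This contradicts the maximum principle.

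Since \(S\) is strictly stable, a collar of \(S\) in \(\Omega\) is foliated by spheres \(\partial G_t\) of constant mean curvature \(H=t\), with lapse \(N>0\) satisfying \(-\Delta N-qN=1\). We follow a computation of Bray \cite{B1}. Write \(A=|\partial G_t|\). Dividing the equation by \(N\), integrating, and using \eqref{eq:gauss}, we find
\[
\int N^{-1}=-\int|\nabla\log N|^2-\int q\le4\pi-3A-\tfrac34H^2A .
\]
Since \(A'=H\int N\), it follows that
\begin{align*}
\frac{d}{dt}\mu(G_t)&=\frac{2A'}{\sqrt A}\Bigl(4\pi-3A-\tfrac34H^2A\Bigr)-2HA^{3/2}\\
&\ge\frac{2H}{\sqrt A}\Bigl(\int N\int N^{-1}-A^2\Bigr)\ge0 .
\end{align*}
By the observation and \eqref{eq:max}, equality holds for small \(t\). So the leaves are umbilic, \(N\) is constant on each of them, and \(R=6\). The metric on the collar is then a warped product \(ds^2+r(s)^2g_0\), and \(R=6\) forces \(g_0\) to have constant curvature, which we normalize to be \(1\). The equation \(\mu=\mu_0\) becomes \(r'^2=1-r^2-2m/r\), with \(2m=r_b(1-r_b^2)\) and \(4\pi r_b^2=a\). This is \eqref{eq:sds}, and \(4\pi r_c^2=W\) by the assumed equality.

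Let \(A_1\in(a,W]\) be the supremum of the areas up to which this collar extends, through the interior of \(\Omega\), with leaves that bound tight domains. We must show that \(A_1=W\). Suppose not, and let \(G_0\) now denote the union of these domains. It is small, and \(p(G_0)=P(G_0)=A_1\). The leaves converge smoothly to an immersed sphere in \(\Omega\) with constant \(H>0\). This sphere is embedded, because the complement of a set that minimizes perimeter among nearby supersets has positive lower density at boundary points. So \(G_0\) is a smooth tight domain with \(\mu(G_0)=\mu_0\).

Any other envelope of \(G_0\) would have the same perimeter, and its connected boundary would miss an open subset of \(\partial G_0\). By Lemma \ref{lem:envelope} it would have strictly smaller \(h\), contrary to \eqref{eq:max}. Hence \(G_0\) is its own only envelope.

Run classical inverse mean curvature flow from \(\partial G_0\) in each metric \(g_i\). These metrics are bounded in \(C^{1,1}\) and \(H>0\) initially. So the flows exist for a uniform time with uniform \(C^{2,\alpha}\) bounds, and subconverge to a flow \(G_t\) for \(\hat g\). The smooth form of (c) gives, in the limit,
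\[
\mu(G_t)\ge\mu_0+\int_0^tP(G_s)^{1/2}\int_{\partial G_s}(R_{\hat g}-6)\,ds .
\]
By the observation, \(G_t\) is tight for small \(t\). Then \eqref{eq:max} and Lemma \ref{lem:cyl}(1) show that the flow does not enter any cylinder \(C_j\). As it moves with positive speed, \(\partial G_0\) lies in the interior of \(\Omega\). There the metric is smooth, and \(\mu(G_t)=\mu_0\) together with the identity
\[
\frac{d}{dt}\mu(G_t)=P(G_t)^{1/2}\int_{\partial G_t}\Bigl(2\frac{|\nabla H|^2}{H^2}+|\II|^2-\frac{H^2}{2}+R-6\Bigr)
\]
shows that the leaves are umbilic with constant mean curvature and that \(R=6\). As before, the metric is \eqref{eq:sds}. The collar thus extends beyond \(A_1\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the interior of \(\Omega\) contains a two-sided stable minimal surface, then \(A_c\le4\pi/3\). Since \(A_b<4\pi/3\), inequality \eqref{eq:main} is strict. Otherwise \(\Omega\) is an exterior region, and \eqref{eq:main} follows from Lemma \ref{lem:least} and Theorem \ref{thm:width}. Equality forces \(A_c=W\) and equality in Theorem \ref{thm:width}, which gives the rigidity statement.

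It remains to see that equality occurs. Let \(0<r_b<1/\sqrt3\), define \(r_c>r_b\) by \(r_b^2+r_br_c+r_c^2=1\), and let \(\Omega\) be the double of \eqref{eq:sds} across \(\{r=r_c\}\). On a minimal slice \(\operatorname{Ric}(\nu,\nu)=3-r^{-2}\), so the boundary is strictly stable and the middle slice is unstable.

Let \(\Sigma\) be a connected two-sided stable minimal surface in the interior. The normal component of a rotation field is a Jacobi field on \(\Sigma\). Its integral is zero, because \(\Sigma\) is homologous to a multiple of a slice. By stability it vanishes identically. Thus \(\Sigma\) is a slice, which is impossible. So \(\Omega\) is an exterior region. It contains no one-sided surfaces, and Lemma \ref{lem:least} gives \(A_c=W\).

Put \(\rho=r_c(r-r_b)/(r_c-r_b)\le r\). This maps each half of \(\Omega\) onto a hemisphere of radius \(r_c\), with metric \(d\rho^2/(1-\rho^2/r_c^2)+\rho^2g_{S^2}\), and collapses \(\partial\Omega\) to the poles. Since \(V=(r-r_b)(r_c-r)(r+r_b+r_c)/r\), the map is \(1\)-Lipschitz provided that
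\[
r(r+r_c-2r_b)-r_c^2(r-r_b)(r+r_b+r_c)\ge0 .
\]
The left side equals
\[
r_b\bigl[(r_b+r_c)(r^2+rr_c+r_c^2)-2r\bigr]\ \ge\ r_br\bigl[3(1-r_b^2)-2\bigr]>0 .
\]
Along any path from \(D_I\) to \(D_I\cup\Omega\), some set has an image with half the volume of the round sphere. The isoperimetric inequality then gives \(W\ge4\pi r_c^2\). The middle slice shows that \(A_c\le4\pi r_c^2\). Hence \(A_c=4\pi r_c^2\), and equality holds in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The connected two-sided stable minimal surfaces are spheres of bounded area. Since \(g\) is bumpy, they are strictly stable and, by \cite{Sh}, finite in number. Cut \(M\) along a maximal disjoint family of them that contains \(S\), and let \(\Omega\) be a piece adjacent to \(S\). It is an exterior region. The min-max theorem gives \(W>|S|\) and a connected two-sided minimal surface \(\Sigma\) of index one in the interior with \(|\Sigma|\le W\). By Lemma \ref{lem:least}, \(|\Sigma|=W\). Theorem \ref{thm:width} now gives the estimate.
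\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
Let \(a\) be the least area of a boundary component. For every \(I\), the boundary of one of the sets \(D_I\) and \(D_I\cup\Omega\) contains at least \(n\) components of \(\partial\Omega\). Hence \(W\ge na\), and Theorem \ref{thm:width} gives \((1+\sqrt n+n)a\le4\pi\).
\end{proof}

\end{document}
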